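\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,url}

\newcommand{\Aff}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\pp}{{\mathfrak p}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[One universal and three existential quantifiers]
{Defining the integers with one universal and three existential quantifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define $\Z$ in $\Q$, and the ring of integers in any given number field,
by a polynomial equation preceded by $1$ universal and $3$ existential quantifiers.
With a second universal quantifier, one explicit formula serves for all number fields at once.
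We also give a formula with $1$ universal and $2$ existential quantifiers
that fails at every nonintegral rational number,
and that defines $\Z$ if elliptic curves over $\Q$ have finite Tate--Shafarevich groups.
One quantifier of each kind is not enough.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

\subsection{Background}
J.~Robinson \cite{Rob49} discovered that $\Z$ is first-order definable in the field $\Q$.
Much later work has been devoted to making such a definition as simple as possible.
To compare the results, say that a formula has {\em type $(m,n)$} if it reads
\[
(\forall a_1,\ldots,a_m)(\exists x_1,\ldots,x_n)\;
F(t,a_1,\ldots,a_m,x_1,\ldots,x_n)=0
\]
for a polynomial $F$.
These are the $\Pi_2^+$-formulas of G.~Cornelissen and K.~Zahidi \cite{CZ07},
who singled out the number $m$ of universal quantifiers as a measure of complexity.

B.~Poonen \cite{Poo09a} defined $\Z$ in $\Q$ by a formula of type $(2,7)$.
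He also found a longer $\Pi_2^+$-formula that defines the ring of integers $\OO_k$
in every number field $k$.
Progress since then has been of three kinds.
\begin{enumerate}
\item
J.~Koenigsmann \cite{Koe16} gave a definition of $\Z$ with $m=1$,
at the price of a long block of existential quantifiers.
\item
Koenigsmann also proved that $\Q-\Z$ is diophantine,
and J.~Park \cite{Par13} extended this to number fields.
A diophantine definition of the complement with $r$ unknowns
amounts to a definition of type $(r,1)$,
the last quantifier expressing an inequation.
N.~Daans \cite{Daa24} reached $r=10$,
and Z.-W.~Sun \cite{Sun26a} reached $r=7$ and, in a later version, $r=4$.
See also \cite{Dio26} for representations with three unknowns.
All of these have $m \ge 3$.
\item
After the announcement \cite{OAI26} of a negative solution to Hilbert's tenth problem over $\Q$,
M.~Bhargava and A.~Burungale \cite{BB26}, among others, showed that $m=0$ is possible.
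Sun \cite{Sun26b} obtained type $(0,26)$,
and Sun and Li obtained type $(0,19)$, as reported in \cite{PN26}.
Using recently announced proofs of the $abc$ conjecture and of Vojta's inequality,
M.~Prunescu and R.~Negulescu \cite{PN26} obtain type $(0,10)$;
they credit the same count to Brox.
\end{enumerate}
To our knowledge, the best count with $m \le 1$ is thus $n=10$,
and the best count with $m \le 2$ is still Poonen's $n=7$.

\subsection{Our results}
We lower both numbers in Poonen's theorem at the same time.
\begin{enumerate}
\item[(a)]
The set $\Z$ has a definition of type $(1,3)$ in $\Q$.
The same holds for each ring of $S$-integers in each number field
(Theorem~\ref{T:one universal}).
\item[(b)]
One explicit formula of type $(2,3)$, with integer coefficients,
defines $\OO_k$ in every number field $k$ (Theorem~\ref{T:uniform}).
\item[(c)]
With $T=4t^8+2$, the formula
\[
(\forall a)(\exists x,y)\; \bigl(x^3+Tx^2-(T+3)x+1\bigr)\,y^2=a^2+1
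\]
of type $(1,2)$ is false for every $t \in \Q-\Z$.
It is true for every $t \in \Z$ if the Tate--Shafarevich groups
of elliptic curves over $\Q$ have finite $2$-primary part (Theorem~\ref{T:two existential}).
\item[(d)]
No formula of type $(1,1)$ defines $\Z$ in $\Q$ (Theorem~\ref{T:lower bound}).
\end{enumerate}
So the least $n$ for which $\Z$ has a definition of type $(1,n)$ is $2$ or $3$,
and it is $2$ under the finiteness hypothesis.
We have not been able to remove that hypothesis from the second half of (c).
Everything else is unconditional, and none of the proofs uses the preprints cited above.
We do not improve the bound for $m=0$.

Geometrically, (a) provides a hypersurface $V \subset \Aff^5$ over $\Q$,
with coordinate projections $V \to \Aff^2 \to \Aff^1$,
such that a rational number $t$ is an integer exactly when
the induced map $V_t \to \Aff^1$ on the fibers above $t$ is surjective on rational points.
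In (c), $V$ is replaced by a family of curves of genus~$1$.

The three formulas come from quaternion algebras,
from the Brauer--Manin obstruction on Ch\^atelet surfaces,
and from the parity of $2$-Selmer ranks.
We treat them in this order.

\section{Quaternion algebras}\label{S:quaternion algebras}

Let $k$ be a number field.
We identify a finite place $v$ with its valuation $k_v^\times \twoheadrightarrow \Z$,
and we write $(\;,\;)_v$ for the Hilbert symbol at any place.
By Hensel's lemma,
\begin{equation}\label{E:square}
1+4r \in k_v^{\times 2} \quad\text{whenever } v(r)>0.
\end{equation}

In this section, $a,b \in k$ and $A=a^2+4$, and we assume $Ab \ne 0$.
Let $H$ be the quaternion algebra over $k$ with generators $i,j$ and relations
$i^2=A$, $j^2=b$, $ij=-ji$.
Let $\Delta$ be the set of places at which $H$ ramifies.
Since $A$ is positive at every real place, all places in $\Delta$ are finite;
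this way of avoiding the real places is taken from \cite{Daa21}.
The first lemma is standard.
Its use as a test for integrality goes back to Robinson;
see also \cite[Lemma~4.1]{Daa24}.

\begin{lemma}\label{L:ternary}
An element $\delta \in k^\times$ has the form $Ax^2+by^2-Abz^2$ with $x,y,z \in k$
if and only if $\delta \notin k_v^{\times 2}$ for all $v \in \Delta$.
\end{lemma}

\begin{proof}
By the Hasse--Minkowski theorem, it suffices to decide when the form represents $\delta$ over each $k_v$.
For $v \notin \Delta$ the form is isotropic, so it represents everything.
For $v \in \Delta$, note that $Ax^2+by^2-Abz^2=(xi+yj+zij)^2$.
In the division algebra $H \otimes k_v$, a nonzero pure quaternion generates a quadratic field extension of $k_v$,
and every quadratic field extension of $k_v$ arises in this way.
So the nonzero values of the form are the nonsquares.
\end{proof}

The next lemma supplies a rational function of $a$ and $b$ that vanishes modulo every ramified place.
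It spends no quantifiers and needs no exception for small or dyadic primes.

\begin{lemma}\label{L:commutator}
If $v \in \Delta$, then $v(a) \ge 0$ and $b \ne -1$, and the element
\[
\mu=\frac{a^2Ab}{(1+b)^2}
\]
satisfies $v(\mu)>0$.
\end{lemma}

\begin{proof}
The elements $h$ of the division algebra $H \otimes k_v$ with $v(\Nrd h) \ge 0$ form its maximal order $R$.
Those with $v(\Nrd h)>0$ form a two-sided ideal $P$, and $R/P$ is a finite field.

The element $u=(a+i)/2$ has reduced norm $-1$.
So $u \in R$, and its reduced trace $a$ is integral.
Next, $u+j \ne 0$ has reduced norm $-(1+b)$, so $b \ne -1$.
Therefore
\[
h=\frac{(u+j)^2}{1+b}=\frac{u^2+b+aj}{1+b}
\]
has reduced norm $1$ and lies in $R$.
Since $R/P$ is commutative, $P$ contains $uh-hu=aij/(1+b)$.
The reduced norm of this element is $\mu$.
\end{proof}

\section{A definition valid in all number fields}\label{S:uniform}

\begin{theorem}\label{T:uniform}
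Put $A=a^2+4$ and $D=(1+b)^2+a^2A^2bt^2$.
In every number field $k$, the formula
\[
(\forall a,b)(\exists x,y,z)\; Ax^2+by^2-Abz^2=D\bigl(a^2D+4(1+b)^2\bigr)
\]
holds if and only if $t \in \OO_k$.
\end{theorem}

\begin{proof}
Let $\delta$ be the right-hand side of the equation.
When $Ab(1+b) \ne 0$, put $e=A\mu t^2$, with $\mu$ as in Lemma~\ref{L:commutator}.
Then $D=(1+b)^2(1+e)$.
If also $e \ne -1$, then $D \ne 0$ and
\begin{equation}\label{E:delta}
\frac{\delta}{D^2}=a^2+\frac{4}{1+e}=A\left(1-\frac{4\mu t^2}{1+e}\right).
\end{equation}

Suppose that $t \in \OO_k$, and let $a,b \in k$.
If $Ab=0$, then $\delta=A(1+b)^4$, and $(x,y,z)=((1+b)^2,0,0)$ is a solution.
If $\delta=0$, then $(0,0,0)$ is a solution.
In the remaining case we use Lemma~\ref{L:ternary}.
Let $v \in \Delta$.
Lemma~\ref{L:commutator} gives $b \ne -1$, $v(\mu t^2)>0$ and $v(e)>0$.
By \eqref{E:square} and \eqref{E:delta}, $\delta \in Ak_v^{\times 2}$.
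But $A$ is not a square in $k_v$, because $H$ ramifies at $v$.
So the equation has a solution.

Now suppose that $v(t)<0$ for a finite place $v$, with residue field $\F_q$.
There are $q+1$ elements of norm $-1$ in $\F_{q^2}$, and at most two of them lie in $\F_q$.
Hence we can choose $a \in \OO_k$ such that $X^2-aX-1$ is irreducible modulo $v$.
Then $a$ and $A$ are units at $v$, and $k_v(\sqrt{A})$ is the unramified quadratic extension of $k_v$.
Choose $b \in k$ with $v(b)=1$.
Then $v \in \Delta$ and $v(e)=1+2v(t)<0$.
By \eqref{E:square} and the first equality in \eqref{E:delta}, $\delta \in k_v^{\times 2}$.
By Lemma~\ref{L:ternary}, the equation has no solution for this pair $(a,b)$.
\end{proof}

\begin{remark}
A definition valid in all number fields cannot be existential.
Indeed, an existential formula satisfied by all integers
is satisfied in $\overline{\Q}$ by all but finitely many elements,
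and hence by a nonintegral element in some number field.
\end{remark}

\section{Removing a universal quantifier}\label{S:one universal}

Poonen \cite{Poo09a} observed that, because of Tsen's theorem,
a one-parameter family of quaternion algebras is everywhere split at infinitely many primes.
So the approach of Section~\ref{S:uniform} does not carry over to one parameter.
Instead we let a pole of $t$ produce a Brauer--Manin obstruction.

\begin{theorem}\label{T:one universal}
Let $k$ be a number field, and let $S_0$ be a finite set of finite places of $k$.
The ring $\OO_{k,S_0}$ of $S_0$-integers is defined in $k$
by a formula of type $(1,3)$ with coefficients in $k$.
In particular, $\Z$ is defined in $\Q$ by a formula of type $(1,3)$ with coefficients in $\Z$.
\end{theorem}

The surfaces in the proof have the shape of Iskovskikh's example \cite{Isk71}.
That the obstruction on such a surface disappears when the parameter $a$ has odd valuation at a general prime
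is the idea behind Poonen's diophantine definition of the nonsquares \cite{Poo09b}.
We arrange for the surface to degenerate at the poles of $t$,
in such a way that the obstruction survives when that prime is a pole.

We begin by choosing constants, in the following order.
\begin{itemize}
\item
A prime $\ell>25$ with $\ell \equiv 1 \pmod 4$ that splits completely in $k$,
a place $w$ above $\ell$,
and a positive integer $\beta$ that is a quadratic nonresidue modulo $\ell$.
\item
A finite set $S_1$ of finite places, none above $\ell$, that generates the class group of $k$
and contains all places dividing $2\beta$ and all places whose residue field has at most $25$ elements.
\item
A positive integer $\gamma$ with $\beta\gamma \equiv -1 \pmod{\ell}$
and $v(\gamma) \ge 4v(2)+3$ for all $v \in S_1$.
\end{itemize}
Let $S$ consist of $S_0$ and the places dividing $\gamma(1+\beta\gamma)(1+2\beta\gamma)$.
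It contains $S_1$ and $w$.

For $t,a \in k$ with $a \ne 1$ and $at^2 \ne 1$, define
\[
c=\gamma\left(\frac{a}{a-1}+\frac{1}{1-at^2}\right),\qquad
f(x)=x^2-c,\qquad g(x)=1-\beta f(x),
\]
and consider the equation
\begin{equation}\label{E:Chatelet}
y^2-az^2=f(x)g(x).
\end{equation}
Call $(t,a)$ {\em admissible} if $a$ is not a square in $k$,
and $v(a)>0$ and $v(at^2)>0$ for all $v \in S_1$.
Fix an admissible pair.
If $v$ is a finite place with $v(a)$ odd, then $v(a)$ and $v(at^2)$ are nonzero.
So $c$ is integral at $v$, and
\begin{equation}\label{E:c mod v}
c \equiv \nu\gamma \pmod{v},
\end{equation}
where $\nu \in \{0,1,2\}$ counts how many of the two inequalities $v(a)<0$ and $v(at^2)>0$ hold.

Define the {\em invariant} of a solution of \eqref{E:Chatelet} over $k_v$
to be $(a,f(x))_v$ if $f(x) \ne 0$, and $(a,g(x))_v$ if $g(x) \ne 0$.
At least one of these applies, and by \eqref{E:Chatelet} they agree when both do.
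Let $I_v \subseteq \{\pm 1\}$ be the set of invariants of solutions over $k_v$.

\begin{lemma}\label{L:local invariants}
We have $I_v=\{1\}$, except possibly when $v$ is a finite place outside $S_1$ with $v(a)$ odd.
For such a place, $I_v$ is nonempty, and the following hold.
\begin{enumerate}
\item[(i)] If $c$ and $1+\beta c$ are units at $v$, then $I_v=\{\pm 1\}$.
\item[(ii)] If $v(c)>0$, then $I_v=\{1\}$.
\item[(iii)] If $v=w$ and $v(1+\beta c)>0$, then $I_v=\{-1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a$ is a square in $k_v$, then clearly $I_v=\{1\}$.
Assume that it is not.

Suppose that $v$ is real.
Then $a<0$, so $c>0$, and some $x$ satisfies $0<f(x)<1/\beta$.
This gives a solution.
Since $\beta f+g=1$, every solution has $f(x),g(x) \ge 0$, so its invariant is $1$.

Suppose that $v \in S_1$.
Admissibility gives $v(c) \ge 4v(2)+3$.
By \eqref{E:square}, $f(x)$ is a nonzero square if $v(x) \le v(2)+1$,
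and $g(x)$ is a nonzero square if $v(x) \ge v(2)+1$.
So all invariants are $1$, and any $x$ with $v(x)=v(2)+1$ gives a solution.

Suppose that $v \notin S_1$ is finite and $v(a)$ is even.
Then $k_v(\sqrt{a})/k_v$ is unramified, and its norms are the elements of even valuation.
Neither $a$ nor $at^2$ is congruent to $1$, since $a$ is a nonsquare; so $c$ is integral.
If $v(x)<0$, then $f(x)$ and $g(x)$ have even valuation, and we get a solution with invariant $1$.
If $v(x) \ge 0$, then $f(x)$ or $g(x)$ is a unit, so any solution has invariant $1$.

Finally, suppose that $v \notin S_1$ and $v(a)$ is odd.
Let $\chi$ be the quadratic character of the residue field $\F_q$, where $q>25$.
For a unit $r$ we have $(a,r)_v=\chi(\bar r)$.
The reductions $\bar f=x^2-\bar c$ and $\bar g=(1+\beta\bar c)-\beta x^2$ are coprime quadratic polynomials,
and at least one is separable.
The Weil bound therefore gives
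$\bigl|\sum_{x \in \F_q}\chi(\bar f(x)\bar g(x))\bigr| \le 3\sqrt{q}<q-4$.
So $\bar f\bar g$ takes a nonzero square value, and $I_v \ne \emptyset$.

(i) Here both reductions are separable, so each of $\sum\chi(\bar f(x))$ and $\sum\chi(\bar g(x))$ is $\pm 1$.
For $\epsilon=\pm 1$ it follows that
\[
\sum_{x \in \F_q}\bigl(1+\epsilon\chi(\bar f(x))\bigr)\bigl(1+\epsilon\chi(\bar g(x))\bigr)
\ge q-2-3\sqrt{q}>8.
\]
The zeros of $\bar f\bar g$ contribute at most $8$.
So $\chi(\bar f(x))=\chi(\bar g(x))=\epsilon$ for some $x \in \F_q$,
and a lift of $x$ gives a solution with invariant $\epsilon$.

(ii) If $v(x) \le 0$, then $f(x)$ is a nonzero square.
If $v(x)>0$, then $g(x)$ is a nonzero square.

(iii) Both $\beta$ and $-\beta$ are nonsquares in the residue field $\F_\ell$.
If $v(x)>0$, then $f(x) \equiv 1/\beta$.
If $v(x) \le 0$, then $g(x) \in -\beta k_v^{\times 2}$.
In either case the invariant is $-1$.
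\end{proof}

\begin{lemma}\label{L:global Chatelet}
For an admissible pair, \eqref{E:Chatelet} has a solution in $k$
if and only if one can choose $\epsilon_v \in I_v$ for all $v$ so that $\prod_v \epsilon_v=1$.
\end{lemma}

\begin{proof}
Necessity is Hilbert reciprocity.
For sufficiency, if $fg$ has a root in $k$, take $y=z=0$.
Otherwise $f$ and $g$ are coprime irreducible quadratic polynomials,
and \eqref{E:Chatelet} is an open subset of a smooth projective Ch\^atelet surface $X$.
The Brauer group of $X$ is generated, modulo constant classes, by the quaternion algebra $(a,f(x))$;
see \cite[\S7.1]{Sko01}.
So the hypothesis gives an adelic point of $X$ orthogonal to the Brauer group,
with all its components in \eqref{E:Chatelet}.
By the theorem of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite[Theorem~8.11]{CSS87},
$X(k)$ is dense in the set of adelic points orthogonal to the Brauer group.
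Hence $X(k)$ meets the open subset \eqref{E:Chatelet}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:one universal}]
Let $\Gamma$ be the group of $a \in k^\times$ having even valuation at all finite places outside $S$.
It is a finite union of square classes.
Let $Z$ be the set of $(t,a) \in k^2$ that satisfy at least one of the following conditions:
\begin{enumerate}
\item $a=0$, and $v(t) \ge 0$ for all $v \in S-S_0$;
\item $a \in \Gamma$;
\item $a \ne 0$, and some $v \in S_1$ has $v(a) \le 0$ or $v(at^2) \le 0$;
\item $a(a-1)(at^2-1) \ne 0$, and \eqref{E:Chatelet} has a solution in $k$.
\end{enumerate}
We use two results from \cite[Propositions 4.2 and~2.2]{Daa24}.
First, a finite intersection of valuation rings of $k$ has an existential definition with $3$ quantifiers.
Second, a subset of $k^r$ defined by an existential formula with $3$ quantifiers,
in which inequations, conjunctions and disjunctions are allowed,
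is defined by $3$ existential quantifiers followed by a single polynomial equation.
The first result applies to (1), and also to (3),
since $v(r) \le 0$ means that $r \ne 0$ and $1/r$ is integral at $v$.
Condition (2) needs $1$ quantifier, and (4) needs $3$.
The members of a disjunction can share their quantifiers, and denominators can be cleared.
So there is a polynomial $F$ over $k$ with
\[
Z=\{(t,a) \in k^2 : (\exists x,y,z)\; F(t,a,x,y,z)=0\}.
\]
It remains to show that $t \in \OO_{k,S_0}$ if and only if $(t,a) \in Z$ for all $a \in k$.

Let $t \in \OO_{k,S_0}$, and suppose that $(t,a)$ satisfies none of (1), (2), (3).
Then $(t,a)$ is admissible, and $v(a)$ is odd for some finite $v \notin S$.
Since $v(t) \ge 0$, we have $v(a)<0$ or $v(at^2)>0$.
By \eqref{E:c mod v}, $c$ is congruent to $\gamma$ or $2\gamma$, so $c$ and $1+\beta c$ are units at $v$.
By Lemma~\ref{L:local invariants}, $I_v=\{\pm 1\}$, and the set of invariants at every other place is nonempty.
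Lemma~\ref{L:global Chatelet} now gives (4).

Conversely, suppose that $t$ has a pole at a finite place $\pp \notin S_0$.
If $\pp \in S$, then $(t,0) \notin Z$.
Assume that $\pp \notin S$.
Since $S_1$ generates the class group, some $a \in k^\times$ has odd valuation at $\pp$ and at $w$,
and even valuation at all other finite places outside $S_1$.
By weak approximation, we may multiply $a$ by a square so that $a$ is a uniformizer at $\pp$,
and so that $v(a)>0$ and $v(at^2)>0$ for all $v \in S_1 \cup \{w\}$.
Then $(t,a)$ is admissible, and (1), (2), (3) fail.
The element $at^2$ has a pole at $\pp$.
So \eqref{E:c mod v} gives $c \equiv 0$ at $\pp$ and $c \equiv \gamma$ at $w$.
By Lemma~\ref{L:local invariants}, $I_w=\{-1\}$, and $I_v=\{1\}$ for every $v \ne w$, including $v=\pp$.
By Lemma~\ref{L:global Chatelet}, (4) fails too, so $(t,a) \notin Z$.
\end{proof}

\section{Removing an existential quantifier}\label{S:two existential}

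From now on the ground field is $\Q$.
Given $t \in \Q$, put
\[
T=4t^8+2,\qquad f(x)=x^3+Tx^2-(T+3)x+1.
\]

\begin{theorem}\label{T:two existential}
Consider the formula
\begin{equation}\label{E:three quantifiers}
(\forall a)(\exists x,y)\; f(x)\,y^2=a^2+1.
\end{equation}
\begin{enumerate}
\item[(i)] If $t \notin \Z$, then \eqref{E:three quantifiers} is false.
\item[(ii)] If $t \in \Z$, and if the Tate--Shafarevich group of every quadratic twist of $y^2=f(x)$
has finite $2$-primary part, then \eqref{E:three quantifiers} is true.
\end{enumerate}
\end{theorem}

The elliptic curve $E\colon y^2=f(x)$ belongs to the family studied by L.~Washington \cite{Was87}.
The discriminant of $f$ is $(T^2+3T+9)^2$, and the usual invariants of $E$ satisfy
\begin{equation}\label{E:invariants}
j=256(T^2+3T+9),\qquad -c_6/c_4=4T+6=16t^8+14.
\end{equation}
So $j$ has the same poles as $t$.
It is known that the parity of the Selmer rank can stay constant under quadratic twisting,
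and that a place of multiplicative reduction prevents this; see \cite{DD09} and \cite{MR10}.
We turn this phenomenon into a test for integrality.

For $d \in \Q^\times$, let $E^d$ be the curve $dy^2=f(x)$, and let $s(d)=\dim_{\F_2}\Sel_2(E^d)$.
Identify $E^d[2]$ with $E[2]$, and let $W_v(d) \subseteq H^1(\Q_v,E[2])$ be the Kummer image of $E^d(\Q_v)$.
Kramer's congruence \cite{Kra81}, in the form given in \cite[Theorem~2.7 and Lemma~2.9]{MR10}, states that
\begin{equation}\label{E:Kramer}
s(d) \equiv s(1)+\sum_v \delta_v(d) \pmod 2,
\qquad\text{where }
\delta_v(d)=\dim_{\F_2}\frac{W_v(1)}{W_v(1) \cap W_v(d)}.
\end{equation}
Moreover, $\delta_v(d)$ is the dimension of the cokernel of the norm map $E(\Q_v(\sqrt{d})) \to E(\Q_v)$.
It vanishes when $d$ is a square in $\Q_v$.

\begin{lemma}\label{L:irreducible}
For every $t \in \Q$, the polynomial $f$ is irreducible, with Galois group of order $3$.
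\end{lemma}

\begin{proof}
The discriminant is a nonzero square, so it suffices to exclude a rational root $r/s$, written in lowest terms.
Neither $0$ nor $1$ is a root, so we would have
\[
T=\frac{r^3-3rs^2+s^3}{rs(s-r)},
\]
and this fraction is in lowest terms too.
The denominator of $4t^8+2$ is a square whose odd part is an eighth power.
Hence, among the pairwise coprime positive integers $|r|$, $|s|$, $|s-r|$,
the two odd ones are eighth powers and the even one is a square.
This contradicts Fermat's theorem that $X^4 \pm Y^4=Z^2$ has no solution in nonzero integers.
\end{proof}

\begin{lemma}\label{L:local terms}
Let $d \ne 0$ be a sum of two rational squares, and let $p$ be a prime.
\begin{enumerate}
\item[(i)] If $p$ is odd and $t \in \Z_p$, then $\delta_p(d)$ is even.
\item[(ii)] If $t \in \Z_2$, then $\delta_2(d)=0$.
\item[(iii)] If $t \notin \Z_p$ and $\Q_p(\sqrt{d})$ is the unramified quadratic extension of $\Q_p$,
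then $\delta_p(d)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $f$ has no root in $\Q_p$, then $W_p(1)=0$.
Otherwise $f$ has three roots $e_1,e_2,e_3 \in \Q_p$, and the Kummer image of every twist has dimension $2$.
Since $j \in \Z_p$, the differences of the roots all have the same valuation.
Thus two of the four twists over $\Q_p$ have good reduction,
and their Kummer image is the unramified subgroup.
For either of the other two twists $E^{d'}$, the valuation of $d'(e_1-e_2)$ is odd.
The point $(e_1,0)$ then maps to
\[
\bigl((e_1-e_2)(e_1-e_3),\; d'(e_1-e_2),\; d'(e_1-e_3)\bigr) \in (\Q_p^\times/\Q_p^{\times 2})^3,
\]
whose valuations modulo $2$ are $(0,1,1)$.
The other points of order $2$ give $(1,0,1)$ and $(1,1,0)$.
These three ramified classes are therefore the nonzero elements of $W_p(d')$.
Multiplying $d'$ by a nonsquare unit changes each of them, but not its valuations.
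So any two of the four Kummer images are equal or meet in $0$, and $\delta_p(d) \in \{0,2\}$.

(ii) Here $T \equiv 2 \pmod 4$ and $f \equiv x^3+x+1 \pmod 2$.
So a root $\theta$ of $f$ generates the unramified cubic extension $L$ of $\Q_2$,
and $W_2(d)$ has dimension $1$.
Since $[L:\Q_2]$ is odd, we may identify $H^1(\Q_2,E[2])$ with $L^\times/\Q_2^\times L^{\times 2}$,
in such a way that a point $(x,y)$ of any twist maps to the class of $x-\theta$.
Every unit congruent to $1$ modulo $4$ lies in $L^{\times 2} \cup 5L^{\times 2}$, so its class is trivial.
On the other hand, a unit of trivial class that is $1$ modulo $2$ is $\pm 1$ modulo $4$.
Hence the class $\xi$ of $1-2\theta$ is nontrivial.

We show that $\xi \in W_2(d)$ for every nonzero sum of two squares $d$, including $d=1$; this proves (ii).
Modulo $\Q_2^{\times 2}$, such a $d$ is $1$, $5$, or $2u$ for a unit $u$.
We have $f(0)=1$ and $f(4) \equiv 5 \pmod 8$.
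So in the first two cases $E^d(\Q_2)$ has a point with $x \equiv 0 \pmod 4$.
It maps to the class of $-\theta$, which is $\xi$ because
\[
(\theta^2+\theta)^2=\theta(\theta^3+2\theta^2)+\theta^2
\equiv \theta(\theta-1)+\theta^2=-\theta(1-2\theta) \pmod 4.
\]
In the third case take $x=1/(2u)$.
Then $f(x)/x^3=1+2uT-4u^2(T+3)+8u^3 \equiv 1 \pmod 8$, so $x$ gives a point of $E^d(\Q_2)$.
It maps to the class of $1-2u\theta$, which is again $\xi$.

(iii) By \eqref{E:invariants}, $v_p(j)$ is negative and even,
and $-c_6/c_4=(4t^4)^2\bigl(1+7/(8t^8)\bigr)$ is a square in $\Q_p$.
Both statements hold for $p=2$ as well.
By \cite[Theorem~V.5.3]{Sil94}, $E$ is a Tate curve over $\Q_p$,
and its parameter $q_E$ has even valuation.
The cokernel of the norm map is the quotient of $\Q_p^\times$
by $q_E$ and the norms from $\Q_p(\sqrt{d})$.
These norms are the elements of even valuation, so the cokernel has order $2$.
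\end{proof}

The next lemma is the rank-lowering argument of B.~Mazur and K.~Rubin \cite{MR10}.
We include the proof because we need the twisting prime to be a sum of two squares.

\begin{lemma}\label{L:lowering}
If $s(d) \ge 2$, then there is a prime $q \equiv 1 \pmod 4$ of good reduction for $E^d$
such that $s(dq)=s(d)-2$.
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of $2$ and the primes of bad reduction of $E^d$.
Let $M$ be the field generated by $E[2]$, $\sqrt{-1}$, and the $\sqrt{p}$ for $p \in \Sigma$.
By Lemma~\ref{L:irreducible}, $E[2]$ is an irreducible Galois module,
and $\Gal(M/\Q)$ has a normal subgroup of order $3$ fixing no nonzero element of $E[2]$.
So $H^1(\Gal(M/\Q),E[2])=0$.
Thus every nonzero class in $H^1(\Q,E[2])$ restricts to a nonzero equivariant homomorphism
$\Gal(\overline{\Q}/M) \to E[2]$, which must be surjective.

Choose independent classes $\xi_1,\xi_2 \in \Sel_2(E^d)$.
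The kernels of the restrictions of $\xi_1$, $\xi_2$, $\xi_1+\xi_2$ have index $4$,
so they do not cover $\Gal(\overline{\Q}/M)$.
By the Chebotarev density theorem, there is a prime $q \notin \Sigma$ that splits completely in $M$
and at which all three classes are locally nonzero.
Then $\Sel_2(E^d)$ surjects onto $W_q(d)$, which is the $2$-dimensional unramified subgroup.

We have $q \equiv 1 \pmod 8$, and by quadratic reciprocity $q$ is a square in $\Q_p$ for all $p \in \Sigma$.
Hence $W_v(dq)=W_v(d)$ for all $v \ne q$.
The proof of Lemma~\ref{L:local terms}(i) shows that $W_q(dq) \cap W_q(d)=0$.
Let $\xi \in \Sel_2(E^{dq})$.
Each Kummer image is its own annihilator under the local Tate pairing,
and the local pairings of two global classes sum to zero.
So the localization of $\xi$ at $q$ is orthogonal to $W_q(d)$.
It therefore lies in $W_q(d) \cap W_q(dq)=0$.
It follows that $\Sel_2(E^{dq})$ is the kernel of $\Sel_2(E^d) \to W_q(d)$.
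\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:two existential}]
By Lemma~\ref{L:irreducible}, no twist of $E$ has a rational point of order $2$.
So $f(x)y^2=d$ has a rational solution if and only if $E^d(\Q) \ne 0$.

(i) Let $p$ divide the denominator of $t$.
By Dirichlet's theorem, choose a prime $q_0>7$ of good reduction for $E$, with $q_0 \equiv 1 \pmod 4$,
that is a square in $\Q_r$ for every other prime $r$ dividing this denominator,
and that is a square in $\Q_p$ if and only if $s(1)$ is even.
The extension $\Q_p(\sqrt{q_0})/\Q_p$ is unramified.
By \eqref{E:Kramer} and Lemma~\ref{L:local terms}, $s(q_0)$ is even.
Repeated use of Lemma~\ref{L:lowering} gives a product $d$ of distinct primes congruent to $1$ modulo $4$,
one of them $q_0$, with $s(d)=0$.
Then $E^d(\Q)$ is finite of odd order.
Since $E^d$ has reduction type $\mathrm{I}_0^*$ at $q_0$, a point of odd prime order would have order $q_0$,
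and Mazur's theorem \cite{Maz77} excludes this.
Hence $E^d(\Q)=0$.
Write $d=m^2+n^2$ with $n \ne 0$.
The equation in \eqref{E:three quantifiers} has no solution for $a=m/n$.

(ii) O.~Rizzo \cite{Riz03} proved that $y^2=x^3+Tx^2-(T+3)x+1$ has root number $-1$ for every integer $T$.
By P.~Monsky's theorem \cite{Mon96}, the corank of the $2^\infty$-Selmer group of $E$ is then odd.
Since $E(\Q)[2]=0$, the Cassels--Tate pairing shows that $s(1)$ is odd.
Let $d=a^2+1$ with $a \in \Q$.
By \eqref{E:Kramer} and Lemma~\ref{L:local terms}(i) and (ii), $s(d)$ is odd.
The finiteness hypothesis makes the $2$-torsion of the Tate--Shafarevich group of $E^d$ even-dimensional.
So $E^d(\Q)$ has odd rank, and in particular is nonzero.
\end{proof}

We finish by showing that no further existential quantifier can be removed.
Thin sets are used in a similar way, for formulas with one quantifier, in \cite[\S2]{Daa24}.

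\begin{theorem}\label{T:lower bound}
No formula of type $(1,1)$ defines $\Z$ in $\Q$.
\end{theorem}

\begin{proof}
Suppose that $(\forall a)(\exists x)\,F(t,a,x)=0$ defines $\Z$; then $F \ne 0$.
Call $(t,a) \in \Q^2$ {\em bad} if $F(t,a,x)=0$ has no rational solution $x$.
The first coordinates of the bad pairs form the set $\Q-\Z$.
If no irreducible factor of $F$ had degree $1$ in $x$,
Hilbert's irreducibility theorem would give a bad pair in $\Z^2$.
So $F$ has a factor $P(t,a)x+R(t,a)$ with $P \ne 0$, and all bad pairs satisfy $P(t,a)=0$.

Consider the rational zeros of an irreducible factor of $P$.
If its degree in $a$ is $0$ or at least $2$, their first coordinates form a thin subset of $\Q$.
If its degree in $a$ is $1$, then apart from finitely many values of $t$
they lie on the graph of a rational function $r \in \Q(t)$.
The equation $F(t,r(t),x)=0$ is solvable for all but finitely many integers $t$.
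By Hilbert's irreducibility theorem it has a solution in $\Q(t)$,
so the graph contains only finitely many bad pairs.

Thus $\Q-\Z$ is thin.
This is impossible, because it contains a translate of $\Z$.
\end{proof}

\begin{remark}
A formula of type $(m,0)$ defines a Zariski closed set.
Together with Theorem~\ref{T:lower bound}, this leaves $(0,2)$ as the only type
with fewer quantifiers than \eqref{E:three quantifiers} that might define $\Z$.
We do not know how to exclude it.
\end{remark}

\begin{thebibliography}{Sun26b}

\bibitem[BB26]{BB26}
M.~Bhargava and A.~Burungale,
\emph{A Diophantine definition of $\Z$ in $\Q$},
preprint (2026), arXiv:2611.16130.

\bibitem[CSS87]{CSS87}
J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, and P.~Swinnerton-Dyer,
\emph{Intersections of two quadrics and Ch\^atelet surfaces, I and II},
J. reine angew. Math. \textbf{373} (1987), 37--107, and \textbf{374} (1987), 72--168.

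\bibitem[CZ07]{CZ07}
G.~Cornelissen and K.~Zahidi,
\emph{Elliptic divisibility sequences and undecidable problems about rational points},
J. reine angew. Math. \textbf{613} (2007), 1--33.

\bibitem[Daa21]{Daa21}
N.~Daans,
\emph{Universally defining finitely generated subrings of global fields},
Doc. Math. \textbf{26} (2021), 1851--1869.

\bibitem[Daa24]{Daa24}
N.~Daans,
\emph{Universally defining $\Z$ in $\Q$ with $10$ quantifiers},
J. London Math. Soc. \textbf{109} (2024), no.~2, e12864.

\bibitem[Dio26]{Dio26}
\emph{Diophantine representations over global fields with three unknowns},
preprint (2026), arXiv:2612.28072.

\bibitem[DD09]{DD09}
T.~Dokchitser and V.~Dokchitser,
\emph{Elliptic curves with all quadratic twists of positive rank},
Acta Arith. \textbf{137} (2009), 193--197.

\bibitem[Isk71]{Isk71}
V.~A.~Iskovskikh,
\emph{A counterexample to the Hasse principle for systems of two quadratic forms in five variables},
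Mat. Zametki \textbf{10} (1971), 253--257.

\bibitem[Koe16]{Koe16}
J.~Koenigsmann,
\emph{Defining $\Z$ in $\Q$},
Ann. of Math. (2) \textbf{183} (2016), 73--93.

\bibitem[Kra81]{Kra81}
K.~Kramer,
\emph{Arithmetic of elliptic curves upon quadratic extension},
Trans. Amer. Math. Soc. \textbf{264} (1981), 121--135.

\bibitem[Maz77]{Maz77}
B.~Mazur,
\emph{Modular curves and the Eisenstein ideal},
Publ. Math. IH\'ES \textbf{47} (1977), 33--186.

\bibitem[MR10]{MR10}
B.~Mazur and K.~Rubin,
\emph{Ranks of twists of elliptic curves and Hilbert's tenth problem},
Invent. Math. \textbf{181} (2010), 541--575.

\bibitem[Mon96]{Mon96}
P.~Monsky,
\emph{Generalizing the Birch--Stephens theorem. I. Modular curves},
Math. Z. \textbf{221} (1996), 415--420.

\bibitem[OAI26]{OAI26}
OpenAI,
\emph{Hilbert's tenth problem over the rational numbers},
preprint (2026), \url{github.com/openai/math}.

\bibitem[Par13]{Par13}
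J.~Park,
\emph{A universal first-order formula defining the ring of integers in a number field},
Math. Res. Lett. \textbf{20} (2013), 961--980.

\bibitem[Poo09a]{Poo09a}
B.~Poonen,
\emph{Characterizing integers among rational numbers with a universal-existential formula},
Amer. J. Math. \textbf{131} (2009), 675--682; arXiv:math/0703907.

\bibitem[Poo09b]{Poo09b}
B.~Poonen,
\emph{The set of nonsquares in a number field is diophantine},
Math. Res. Lett. \textbf{16} (2009), 165--170.

\bibitem[PN26]{PN26}
M.~Prunescu and R.~Negulescu,
\emph{Ten existential witnesses for the integers in the rationals},
preprint (2026), arXiv:2612.50279.

\bibitem[Riz03]{Riz03}
O.~G.~Rizzo,
\emph{Average root numbers for a nonconstant family of elliptic curves},
Compositio Math. \textbf{136} (2003), 1--23.

\bibitem[Rob49]{Rob49}
J.~Robinson,
\emph{Definability and decision problems in arithmetic},
J. Symbolic Logic \textbf{14} (1949), 98--114.

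\bibitem[Sil94]{Sil94}
J.~H.~Silverman,
\emph{Advanced topics in the arithmetic of elliptic curves},
Graduate Texts in Mathematics 151, Springer, 1994.

\bibitem[Sko01]{Sko01}
A.~Skorobogatov,
\emph{Torsors and rational points},
Cambridge Tracts in Mathematics 144, Cambridge University Press, 2001.

\bibitem[Sun26a]{Sun26a}
Z.-W.~Sun,
\emph{$\Q \setminus \Z$ is diophantine over $\Q$ with $7$ unknowns}
(in a later version, \emph{with $4$ unknowns}),
preprint (2026), arXiv:2607.28606.

\bibitem[Sun26b]{Sun26b}
Z.-W.~Sun,
\emph{$\Z$ is diophantine over $\Q$ with $26$ unknowns},
preprint (2026), arXiv:2611.14605.

\bibitem[Was87]{Was87}
L.~C.~Washington,
\emph{Class numbers of the simplest cubic fields},
Math. Comp. \textbf{48} (1987), 371--384.

\end{thebibliography}

\end{document}
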